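\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\title{Equations with commuting automorphisms of algebraically closed fields are undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\gal}{Gal}
\DeclareMathOperator{\fix}{Fix}
\DeclareMathOperator{\per}{Per}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\fr}{\mathrm{Fr}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Cc}{\mathbb{C}}
\newcommand{\Ff}{\mathbb{F}}
\newcommand{\xx}{\mathbf{x}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
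\newtheorem{question}[theorem]{Question}

\begin{document}

\begin{abstract}
We show that no algorithm decides whether a finite system of difference polynomial equations has a solution in an algebraically closed field with two commuting automorphisms. This holds in each positive characteristic, and with three commuting automorphisms it holds for the field of complex numbers. We also show that if $G$ is a finitely presented group containing a non-abelian free group, then solvability of equations in arbitrary fields with an action of $G$ is decidable if and only if $G$ is free.
\end{abstract}

\maketitle

\section{Introduction}
This paper is about the analogue of Hilbert's tenth problem for fields with group actions. Let $G$ be a finitely generated group. A \emph{$G$-field} is a field on which $G$ acts by automorphisms. A \emph{$G$-system} is a finite set of polynomial equations with integer coefficients in some unknowns and their translates by elements of $G$. Deciding which $G$-systems are solvable in some member of a class of $G$-fields is the same as deciding the universal theory of this class. For $G=\Zz$ there is an algorithm, since the model companion ACFA of the theory of difference fields is decidable \cite{CH}. In this case it does not matter whether the fields are required to be algebraically closed. For other groups it does, because an action need not extend to the algebraic closure.

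Three groups of negative results are closest to ours.
\begin{enumerate}
\item Hrushovski proved that the theory of $\Zz^2$-fields has no model companion (see \cite[Section 1.11]{Survey}). Beyarslan and Kowalski \cite{BK} obtained the same conclusion for many finitely generated groups, including all the infinite virtually free ones which are not free. Yanagawa \cite{Yan} obtained it for all groups containing a Baumslag--Solitar group.
\item Beyarslan and Kowalski \cite{BK26} proved that no completion of ACFA has a model companion after a second, commuting automorphism is added.
\item Pogudin, Scanlon, and Wibmer \cite{PSW} proved that solvability of $\Zz^2$-systems in \emph{rings of sequences} is undecidable.
\end{enumerate}
The first two items close the usual route to a decision procedure, but they do not say that there is none. The third one depends on zero divisors: solutions of $x^2=x$ in a ring of sequences can record a tiling, while in a field they are constant.

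We prove the following three statements.
\begin{enumerate}
\item[(A)] For every prime $p$, solvability of $\Zz^2$-systems in algebraically closed $\Zz^2$-fields of characteristic $p$ is undecidable (Theorem \ref{main}). Hence the universal theory of algebraically closed fields with two commuting automorphisms is undecidable.
\item[(B)] It is undecidable whether a $\Zz^3$-system has a solution in $\Cc$ for some three commuting automorphisms of $\Cc$ (Theorem \ref{zero}).
\item[(C)] If $G$ is finitely presented and contains a non-abelian free group, then the universal theory of all $G$-fields is decidable if and only if $G$ is free (Theorem \ref{groups}).
\end{enumerate}
To our knowledge, no undecidability result of type (A) or (B) was known for any number of commuting automorphisms. The number two in (A) is optimal. We also obtain that it is undecidable whether a given action of $\Zz^2$ extends to the algebraic closure (Corollary \ref{extend}). Statement (C) applies to $C_2\ast C_3$, to $\Zz\ast C_2$, and to all non-elementary hyperbolic groups which are not free. We do not settle the problem for arbitrary $\Zz^2$-fields, nor for two automorphisms of $\Cc$ (see Section \ref{summary}).

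The idea behind (A) is simple. In characteristic $p$, two commuting automorphisms $\sigma,\tau$ come with a third one, the Frobenius. The action of $\tau$ on Artin--Schreier roots gives an additive character $\chi$ of the fixed field of $\tau$, which is invariant under $\sigma$ and the Frobenius. (Hrushovski's argument uses the Kummer analogue of $\chi$.) For suitable $x,y,w$, finitely many equations force the sequence $n\mapsto\chi(xy\,\sigma^n(w))$ to be constant along the trajectories of one of Conway's generalized Collatz maps. The main work is to show that nothing more is forced. For this, we have to construct a commuting automorphism of an entire algebraic closure.

Section \ref{sec2} develops the tools for constructing commuting automorphisms, and Section \ref{sec3} contains the proof of (A). In Section \ref{sec4}, we prove (B) and (C) and list what remains open.

\section{Absolute Galois groups of difference fields}\label{sec2}
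In Sections \ref{sec2} and \ref{sec3}, all fields have a fixed characteristic $p>0$. We write $k^{\alg}$, $k^{\perf}$, and $\gal(k)$ for the algebraic closure, the perfect hull, and the absolute Galois group of $k$. We put $\Ff:=\Ff_p^{\alg}$, $\fr(a):=a^p$, and $\wp:=\fr-1$. Every perfect field is an $\Ff_p[t^{\pm1}]$-module, where $t$ acts as $\fr$. We denote this action by a dot.

If $\tau$ is an automorphism of an algebraically closed field, we define an additive map from the fixed field of $\tau$ to $\Ff_p$ by
$$\chi_\tau(a):=\tau(b)-b,\qquad\text{where }\wp(b)=a.$$
If an automorphism $\gamma$ commutes with $\tau$, then clearly
\begin{equation}\label{inv}
\chi_\tau\circ\gamma=\chi_\tau .
\end{equation}

For the rest of this section, $\gamma$ is an automorphism of an ambient algebraically closed field. A subfield $k$ is \emph{stable} if $\gamma(k)=k$. We denote by $\fix_\gamma(k)$ its fixed field and by $\per_\gamma(k)$ its subfield of \emph{periodic} elements, that is, those with a finite orbit. We often omit the subscript. The letter $\Omega$ denotes a stable algebraically closed subfield, $z$ is transcendental over $\Omega$, and $\Omega':=\Omega(z)^{\alg}$.

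\subsection{Periodic elements and coboundaries}

\begin{lemma}\label{basic}
Let $k$ be perfect and stable.
\begin{enumerate}
\item We have $\per(k^{\alg})=\per(k)^{\alg}$.
\item If $\per(k)\subseteq\Ff$, $h\in k^{\alg}$, and $(\gamma-1)h\in k$, then $(t^j-1)\cdot h\in k$ for some $j>0$.
\item If $\gamma(z)=z$, then $\per(\Omega')=\per(\Omega)(z)^{\alg}$. If $\gamma(z)\in z^p+\Omega$, then $\per(\Omega')=\per(\Omega)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) An element is periodic if and only if the coefficients of its minimal polynomial are. Roots of non-zero polynomials with periodic coefficients are periodic.

(2) The differences $h'-h$, where $h'$ is a $k$-conjugate of $h$, form a finite set which is permuted by $\gamma$. By (1), they lie in some $\Ff_{p^j}$. So $h^{p^j}-h$ is fixed by $\gal(k)$.

(3) By (1) applied to $\Omega(z)^{\perf}$, it is enough to consider $h\in\Omega(z)$ with $\gamma^j(h)=h$ for some $j>0$. In the first case, we write $h$ in lowest terms with a monic denominator, and then $\gamma^j$ fixes all the coefficients. In the second case, $\deg\gamma^j(h)=p^j\deg h$, so $h\in\Omega$.
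\end{proof}

\begin{definition}
We call $\Omega$ \emph{normalized} if $\per(\Omega)=\Ff$ and $\gamma$ acts on $\Ff$ as $\fr^{-1}$. In this case, we put
$$N(\Omega):=\Omega/(\gamma-1)\Omega$$
and we write $[a]$ for the class of $a\in\Omega$.
\end{definition}
If $\Omega$ is normalized, then $\fix(\Omega)=\Ff_p$ and $\Ff\subseteq(\gamma-1)\Omega$. A non-zero element of $\Ff_p[t]$ acts on $\Omega$ surjectively, with kernel contained in $\Ff$, so it acts bijectively on $N(\Omega)$. Thus $N(\Omega)$ is a vector space over $\Ff_p(t)$. The next result is a version in characteristic $p$ of a standard argument from the theory of summation (compare \cite{Karr}).

\begin{lemma}\label{sum}
Suppose that $\Omega$ is normalized and $\gamma(z)=z+b$, where $b\in\Omega$ and $[b]\neq0$. Then $\Omega'$ is normalized, and the kernel of $N(\Omega)\to N(\Omega')$ is spanned by $[b]$.
\end{lemma}
\begin{proof}
No element $z-c$ with $c\in\Omega$ is periodic. Otherwise $b-(\gamma-1)c$ would be periodic, so it would lie in $\Ff$, giving $[b]=0$. Suppose that $h\in\Omega(z)$ and $(\gamma^j-1)h\in\Omega$, where $j>0$. Then $\gamma^j$ permutes the monic linear factors of the denominator of $h$, so $h\in\Omega[z]$. Applying this to $h$ and $1/h$, we see that $\per(\Omega(z))\subseteq\Omega$. So $\Omega'$ is normalized by Lemma \ref{basic}(1).

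Clearly, $[b]$ is in the kernel. Let $a=(\gamma-1)h\in\Omega$, where $h\in\Omega'$. By Lemma \ref{basic}(2), after applying a non-zero element of $\Ff_p[t]$ to $a$ and $h$, we may assume that $h\in\Omega(z)$. Then $h\in\Omega[z]$, and we write
$$h(z+T)=h(z)+\sum_{i\geqslant1}h_i(z)T^i .$$
The substitution $z\mapsto z+T$ commutes with $\gamma$, where $\gamma(T):=T$. So each $h_i$ is fixed by $\gamma$, hence $h_i\in\Ff_p$. Therefore $h(z)-h(0)$ is an additive polynomial over $\Ff_p$, say $Q\cdot z$ with $Q\in\Ff_p[t]$. We get $[a]=Q\cdot[b]$.
\end{proof}

\subsection{Cores}
The \emph{core} of a perfect stable field $k$ is the compositum of all its stable finite Galois extensions. Item (1) below is essentially Babbitt's theorem \cite{Bab}. Item (2) is our source of commuting automorphisms; a different one, based on products of inertia elements, is used in \cite{BK26}.

\begin{lemma}\label{lift}
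Let $K$ be the core of a perfect stable field $k$.
\begin{enumerate}
\item Every automorphism of $K$ commuting with $\gamma$ extends to an automorphism of $K^{\alg}$ commuting with $\gamma$.
\item Every additive map $K\to\Ff_p$ vanishing on $\wp K+(\gamma-1)K$ is the restriction of $\chi_\tau$ for some $\tau\in\gal(K)$ commuting with $\gamma$.
\end{enumerate}
\end{lemma}
\begin{proof}
Call an automorphism $\delta$ of a profinite group \emph{ergodic} if it preserves no proper open normal subgroup. Then it preserves no proper open subgroup at all.

\smallskip\noindent
{\bf Claim.} If $\delta$ is an ergodic automorphism of $\mathcal G$, then the map $g\mapsto g^{-1}\delta(g)$ is onto $\mathcal G$.

\smallskip\noindent
\emph{Proof of Claim.} Let $\varrho$ be a non-trivial irreducible continuous complex representation of $\mathcal G$. The operator $\int\varrho(g^{-1}\delta(g))\,dg$ intertwines $\varrho\circ\delta$ and $\varrho$. These representations have different kernels, so the operator is zero. Hence the image of the Haar measure under our map has the same Fourier coefficients as the Haar measure, and the two measures are equal. The image of the map is closed and has full measure, which proves the Claim.

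\smallskip
Let $\mathcal G:=\gal(K)$ and $\delta(g):=\gamma g\gamma^{-1}$. We check that $\delta$ is ergodic. If $K(\xi)$ is a stable finite extension of $K$, then $\gamma(\xi)\in k_1(\xi)$ for some stable finite Galois extension $k_1$ of $k$. The field $k_1(\xi)$ is stable by comparing degrees, and so is its normal closure over $k$. Thus $\xi\in K$.

(1) Let $\tau_0$ be any extension of the given automorphism to $K^{\alg}$. Then $\tau_0\gamma\tau_0^{-1}\gamma^{-1}\in\mathcal G$, so by the Claim it equals $g^{-1}\gamma g\gamma^{-1}$ for some $g\in\mathcal G$. The extension $g\tau_0$ commutes with $\gamma$.

(2) Let $\mathcal G/\mathcal N$ be the maximal elementary abelian $p$-quotient of $\mathcal G$. We show first that $\delta$ is ergodic on $\mathcal N$. Let $\mathcal M$ be an invariant open normal subgroup of $\mathcal N$, and choose an open normal subgroup $\mathcal U$ of $\mathcal G$ with $\mathcal U\cap\mathcal N\subseteq\mathcal M$. Both $[\mathcal U,\mathcal G]$ and $\mathcal U^p$ are contained in $\mathcal U\cap\mathcal N$. So the normalizer of $\mathcal M$ is open and invariant, and $\mathcal M$ is normal in $\mathcal G$. The central elements of order dividing $p$ in $\mathcal G/\mathcal M$ form an invariant subgroup containing the image of $\mathcal U$, so they exhaust $\mathcal G/\mathcal M$. Hence $\mathcal M=\mathcal N$.

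By Artin--Schreier theory, the given map is the restriction of $\chi_g$ for some $g\in\mathcal G$, and its $\gamma$-invariance means that $g^{-1}\delta(g)\in\mathcal N$. By the Claim, $g^{-1}\delta(g)=h^{-1}\delta(h)$ for some $h\in\mathcal N$. We take $\tau:=gh^{-1}$.
\end{proof}

We need to know the core of a rational function field in two cases. We use the following facts about smooth projective curves of genus $g$ with $n$ marked points, where $2g-2+n>0$: their automorphism groups are finite, and they have a coarse moduli scheme $M_{g,n}$ over $\Ff_p$ (see \cite{DM,Kn}).

\begin{lemma}\label{core}
Suppose that $\gamma(z)\in z+\Omega$. Let $P:=\per(\Omega)$, and let $K$ be the core of $\Omega(z)^{\perf}$.
\begin{enumerate}
\item If $\gamma(z)=z$, then $K$ is the compositum of $\Omega$ and $P(z)^{\alg}$.
\item If $\per(\Omega')=P$, then $K=\Omega(z)^{\perf}\big(\wp^{-1}(Pz)\big)$.
\end{enumerate}
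\end{lemma}
\begin{proof}
In both cases, the described field is generated by stable finite extensions, so it is contained in $K$. For the converse, it is enough to consider a stable finite Galois extension $L$ of $\Omega(z)$. Let $Y\to\mathbb P^1$ be the corresponding cover of curves over $\Omega$, and let $g$ be the genus of $Y$.

\smallskip\noindent
{\bf Claim.} If $\gamma$ permutes a finite set $Z$ of places of $L/\Omega$ and $2g-2+|Z|>0$, then $L$ is generated over $\Omega$ by periodic elements.

\smallskip\noindent
\emph{Proof of Claim.} We may replace $\gamma$ by a power, so we assume that it fixes each place in $Z$. Then it fixes the point of $M_{g,|Z|}(\Omega)$ given by $(Y,Z)$, so this point is rational over the algebraically closed field $P$. Hence $(Y,Z)$ is the base change of a pointed curve over a finitely generated subfield of $P$, and we may assume that $\gamma$ fixes this subfield pointwise. Let $L_0\subseteq L$ be the function field of that curve. Let $\delta$ be the automorphism of $L$ which is trivial on $L_0$ and agrees with $\gamma$ on $\Omega$. All the elements $\delta^{-j}\gamma^j$ belong to the finite group $\aut(Y,Z)$. Two of them coincide, so $\gamma^j=\delta^j$ for some $j>0$. Thus $L_0$ consists of periodic elements, which proves the Claim.

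\smallskip
For (1), we apply the Claim to the preimage of $\{0,1,\infty\}$ and use Lemma \ref{basic}(3).

For (2), note that $\gamma$ permutes the finitely many polynomials $z-c$ such that $c\in\Omega$ is a branch point. None of these is periodic, so the cover is unramified over $\mathbb A^1$. Let $Z$ be the fiber over $\infty$. The Galois group $\Delta$ of the cover acts transitively on $Z$ and freely on $Y\setminus Z$. Since $\per(L)\subseteq\Omega$, the Claim gives $g=0$ and $|Z|\leqslant2$. An automorphism of $\mathbb P^1$ exchanging two points has a fixed point elsewhere, so $|Z|=1$.

Thus $Y\setminus Z\cong\mathbb A^1$ and $\Delta$ is a group of translations. So $L$ is the compositum of its subextensions of degree $p$. Each of them corresponds to a quotient of $\mathbb A^1$ by translations, so it has the form $\Omega(\xi)$, where $\xi$ has its only pole over $\infty$ and its conjugates are the elements of $\xi+\Ff_p$. Then $\wp(\xi)$ generates $\Omega(z)$ and has its only pole at $\infty$. After adding a constant to $\xi$, we get $\wp(\xi)=vz$ with $v\in\Omega$. Finally, the set $\{v\in\Omega\mid vz\in\wp L\}$ is $\gamma$-invariant. It is finite, since $vz\notin\wp(\Omega(z))$ for $v\neq0$. Hence it is contained in $P$.
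\end{proof}

\subsection{Two extension results}
The first result creates a commuting automorphism with a prescribed character.

\begin{prop}\label{create}
Suppose that $\Omega$ is normalized and $\gamma(z)=z$. For every additive map $\psi:N(\Omega)\to\Ff_p$, there is $\tau\in\aut(\Omega'/\Omega(z))$ commuting with $\gamma$ such that $\chi_\tau(az)=\psi([a])$ for all $a\in\Omega$.
\end{prop}
\begin{proof}
Let $C:=\Ff_p(z)^{\alg}$ and $A:=\fix(C)$. The group $\gal(C/A)$ is topologically generated by $\gamma$ and it maps onto $\gal(\Ff_p)\cong\widehat{\Zz}$. So this map is an isomorphism and $C=\Ff\otimes_{\Ff_p}A$. By Lemma \ref{core}(1), the core $K$ of $\Omega(z)^{\perf}$ is the fraction field of
$$R:=\Omega\otimes_{\Ff}C=\Omega\otimes_{\Ff_p}A .$$
Since $\Ff_p(t)$ is an injective $\Ff_p[t^{\pm1}]$-module and $z$ is not a torsion element, there is an $\Ff_p[t^{\pm1}]$-linear map $\lambda:A\to\Ff_p(t)$ with $\lambda(z)=1$. We define an additive map
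$$\kappa:R\to N(\Omega),\qquad \kappa(a\otimes v):=\lambda(v)(t^{-1})\cdot[a].$$
It is invariant under $\gamma$ and $\fr$, and $\kappa(az)=[a]$. We will show that
\begin{equation}\label{polar}
R\cap\big(\wp K+(\gamma-1)K\big)=\wp R+(\gamma-1)R .
\end{equation}
Then $\psi\circ\kappa$ extends to an additive map on $K$ vanishing on $\wp K+(\gamma-1)K$, and Lemma \ref{lift}(2) finishes the proof.

Let $f=\wp(h')+(\gamma-1)h$ belong to $R$, where $h,h'\in K$. Choose a subfield $A_0\subseteq A$, finite over $\Ff_p(z)$, such that $f\in R_0:=\Omega\otimes_{\Ff_p}A_0$ and $h,h'$ lie in the fraction field $L$ of $R_0$. Let $Y$ be the smooth projective curve over $\Ff_p$ with function field $A_0$. Then $R_0$ is the ring of functions on $Y_\Omega$ with all poles in $Y(\Ff)$, and
$$D:=L/R_0=\bigoplus_{Q\in Y(\Omega)\setminus Y(\Ff)}L/\mathcal O_Q .$$
The map $\wp$ preserves each summand. The automorphism $\gamma$ permutes the summands with infinite orbits, because $\per(\Omega)=\Ff$. So $\gamma-1$ is injective on $D/\wp D$, and we get $h=\wp(h_1)+h_2$ with $h_1\in L$ and $h_2\in R_0$. Then
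$$f=\wp\big(h'+(\gamma-1)h_1\big)+(\gamma-1)h_2 .$$
Since $R_0$ is integrally closed, $h'+(\gamma-1)h_1\in R_0$. This proves \eqref{polar}.
\end{proof}

Suppose that $\tau$ commutes with $\gamma$, fixes $z$, and $\gamma(z)=z+b$. By \eqref{inv}, we have $\chi_\tau(vb)=\chi_\tau((\gamma-1)(vz))=0$ for every $v$ fixed by $\gamma$ and $\tau$. The second result is a converse to this observation.

\begin{prop}\label{torsor}
Suppose that $\gamma(z)=z+b$, where $b\in\Omega$, and that $\per(\Omega')=\per(\Omega)$. Let $\tau\in\aut(\Omega)$ commute with $\gamma$ and fix $b$ and all elements of $\per(\Omega)$. If $\chi_\tau(vb)=0$ for all $v\in\fix_\gamma(\Omega)$, then $\tau$ extends to an automorphism of $\Omega'$ which commutes with $\gamma$ and fixes $z$.
\end{prop}
\begin{proof}
Let $P:=\per(\Omega)$. The additive map $v\mapsto\chi_\tau(\gamma(v)b)$ on $P$ vanishes on the kernel of $1-\gamma$. So there is an additive map $\kappa:P\to\Ff_p$ such that
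$$\kappa(v)-\kappa(\gamma(v))=\chi_\tau(\gamma(v)b)\qquad(v\in P).$$
By Artin--Schreier theory, the field $K_0:=P(z)^{\perf}(\wp^{-1}(Pz))$ has an automorphism over $P(z)$ which sends $\xi$ to $\xi+\kappa(v)$ whenever $\wp(\xi)=vz$ and $v\in P$. The fields $\Omega$ and $K_0$ are linearly disjoint over $P$. So this automorphism and $\tau$ have a common extension to $\Omega K_0$, which we still call $\tau$.

This extension commutes with $\gamma$ on $\Omega(z)^{\perf}$. If $\wp(\xi)=vz$ with $v\in P$, then $\gamma(\xi)=\xi'+d$, where $\wp(\xi')=\gamma(v)z$ and $\wp(d)=\gamma(v)b$. Therefore
$$\tau\gamma(\xi)=\gamma(\xi)+\kappa(\gamma(v))+\chi_\tau(\gamma(v)b)=\gamma(\xi)+\kappa(v)=\gamma\tau(\xi).$$
By Lemma \ref{core}(2), the field $\Omega K_0$ is the core of $\Omega(z)^{\perf}$, so Lemma \ref{lift}(1) applies.
\end{proof}

\section{Two commuting automorphisms}\label{sec3}
In this section, we reduce the halting problem to solvability of $\Zz^2$-systems in algebraically closed fields.

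\subsection{Conway's iterations}
A finite list of positive rational numbers defines a process on positive integers: multiply the current integer by the first number on the list for which the product is an integer, and halt if there is no such number.

\begin{fact}[Conway \cite{Con}]\label{conway}
There is a list for which the set of starting values $n\geqslant1$ such that the process halts is undecidable.
\end{fact}

We fix such a list and a common denominator $M$ of its entries. Whether a step is possible, and which entry it uses, depends only on the residue $r\in\{0,\ldots,M-1\}$ of the current integer. Let $I$ be the set of residues for which a step is possible. For $r\in I$, let $q_r$ be the entry used, and put $a_r:=q_rM$ and $d_r:=q_rr$. These are integers with $0\leqslant d_r<a_r$. We get a partial map on $\Zz$:
$$g(Mm+r):=q_r(Mm+r)=a_rm+d_r\qquad(r\in I,\ m\in\Zz).$$
It preserves signs. We say that $n$ \emph{halts} if $g^j(n)$ is undefined for some $j$.

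\begin{lemma}\label{flow}
Let $n\geqslant1$. Suppose that there are $R_0,\ldots,R_{M-1}\in\Ff_p(t)$ such that in $\Ff_p(s)$ we have
$$s^n=\sum_{0\leqslant r<M}s^rR_r(s^M)-\sum_{r\in I}s^{d_r}R_r(s^{a_r}).$$
Then $n$ halts.
\end{lemma}
\begin{proof}
For a function $c:\Zz\to\Ff_p$, we put
$$\partial c(i):=c(i)-\sum_{g(j)=i}c(j).$$
Define $c$ by the expansions $R_r=\sum_mc(Mm+r)t^m$ in $\Ff_p((t))$. The assumption says that $\partial c$ is the indicator function of $\{n\}$.

The coefficients of a rational function over a finite field are eventually periodic, so $c$ agrees at all large arguments with a periodic function $c_0:\Zz\to\Ff_p$. The function $\partial c_0$ is periodic and vanishes at all large arguments, so it is zero. Replacing $c$ by $c-c_0$, we may assume that $c$ vanishes at all large arguments.

Let $J$ be the set of positive integers which do not halt. We have $g^{-1}(J)=J$, and $c$ has finite support on $J$. Hence $\sum_{i\in J}\partial c(i)=0$, so $n\notin J$.
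\end{proof}

\subsection{The equations}
Let $E:=I\cup\{*\}$ and $a_*:=M$. Let $\xx$ be the tuple of unknowns
$$x,\quad y,\quad w_{e,i}\ \ (e\in E,\ 0\leqslant i\leqslant a_e),\quad z_r\ \ (0\leqslant r<M),\quad z'_r\ \ (r\in I).$$
In a perfect field, we define $w_{e,i}$ for all $i\in\Zz$ by the rule $w_{e,i+a_e+1}=w_{e,i}^p$. For $i\geqslant0$, this is a monomial in $\xx$. We put
$$h_r:=\begin{cases}w_{*,r}-w_{r,d_r}&\text{if }r\in I,\\ w_{*,r}&\text{if }r\notin I,\end{cases}\qquad\qquad h'_r:=w_{*,0}-w_{r,0}\quad(r\in I).$$
Let $\Phi$ be the following polynomial map with integer coefficients:
\begin{gather*}
x\mapsto x,\qquad y\mapsto y^p,\qquad w_{e,i}\mapsto w_{e,i+1},\\
z_r\mapsto z_r+yh_r,\qquad z'_r\mapsto (z'_r)^p-x(w_{*,1}-w_{r,1}).
\end{gather*}
For $n\geqslant1$, we consider the following $\Zz^2$-system in the unknowns $\xx,u$:
\begin{equation}\tag{$S_n$}
\sigma(\xx)=\Phi(\xx),\qquad\tau(\xx)=\xx,\qquad u^p-u=xy\,w_{*,n},\qquad\tau(u)=u+1 .
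\end{equation}
We set $\alpha:=\fr\circ\sigma^{-1}$. The equation $\sigma(\xx)=\Phi(\xx)$ gives two symmetric lists of relations:
\begin{equation}\label{sym}
\begin{aligned}
\sigma(x)&=x,&\sigma(y)&=y^p,&\sigma(w_{e,i})&=w_{e,i+1},&\sigma(z_r)&=z_r+yh_r,\\
\alpha(y)&=y,&\alpha(x)&=x^p,&\alpha(w_{e,i})&=w_{e,i+a_e},&\alpha(z'_r)&=z'_r+xh'_r .
\end{aligned}
\end{equation}

\begin{lemma}\label{sound}
If $S_n$ has a solution in an algebraically closed $\Zz^2$-field of characteristic $p$, then $n$ does not halt.
\end{lemma}
\begin{proof}
Let $\chi:=\chi_\tau$ and $c_e(i):=\chi(xy\,w_{e,i})$. By \eqref{inv} and \eqref{sym}, for every $m\in\Zz$ we have
\begin{align*}
\chi\big(xy\,\sigma^m(h'_r)\big)&=\chi\big(\sigma^{-m}(y)\,xh'_r\big)=\chi\big((\alpha-1)(\sigma^{-m}(y)z'_r)\big)=0,\\
\chi\big(xy\,\alpha^m(h_r)\big)&=\chi\big(\alpha^{-m}(x)\,yh_r\big)=\chi\big((\sigma-1)(\alpha^{-m}(x)z_r)\big)=0 .
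\end{align*}
The first line says that $c_r=c_*$ for $r\in I$. The second line says that $c_*(Mm+r)$ equals $c_r(a_rm+d_r)$ if $r\in I$, and equals $0$ otherwise. Thus $c_*(i)=c_*(g(i))$ if $g(i)$ is defined, and $c_*(i)=0$ if it is not. So $c_*$ vanishes at all integers which halt. The last two equations of $S_n$ give $c_*(n)=1$.
\end{proof}

\subsection{Construction of solutions}
We will apply the next lemma to both lines of \eqref{sym}, so we state it in a setting which covers both.

Let $\mu_e,\nu_e$ $(e\in E)$ be positive integers. Let $y$, $w_{e,i}$ $(0\leqslant i<\mu_e+\nu_e)$, $z_1,\ldots,z_m$ be algebraically independent over $\Ff_p$, and let $\Omega$ be the algebraic closure of the field they generate. Define $w_{e,i}$ for $i\in\Zz$ by $w_{e,i+\mu_e+\nu_e}=w_{e,i}^p$, and let $W$ be the $\Ff_p$-span of all $w_{e,i}$. Suppose that $\gamma\in\aut(\Omega)$ satisfies
$$\gamma(y)=y^p,\qquad\gamma(w_{e,i})=w_{e,i+\nu_e},\qquad\gamma(z_j)=z_j+yh_j,$$
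where $h_1,\ldots,h_m\in W$. Consider the perfect field
$$B:=\{v\in\Ff_p(y)^{\alg}\mid\gamma(v)=v^p\}.$$
As in the proof of Proposition \ref{create}, choose an $\Ff_p[t^{\pm1}]$-linear map $\lambda:B\to\Ff_p(t)$ with $\lambda(y)=1$.

Let $V:=\bigoplus_{e\in E}\Ff_p(s)\epsilon_e$. We regard it as a vector space over $\Ff_p(t)$, where $t$ multiplies the $e$-th coordinate by $s^{\mu_e}$. On the $B$-span $BW\cong B\otimes_{\Ff_p}W$ of $W$, we define an additive map
$$\Lambda:BW\to V,\qquad\Lambda(v\,w_{e,i}):=\lambda(v)(s^{-\nu_e})\,s^i\epsilon_e .$$
Directly from the definition, $\Lambda$ is $\Ff_p[t^{\pm1}]$-linear and $\Lambda\circ\gamma=\Lambda$.

\begin{lemma}\label{linear}
Assume that $\Lambda(yh_1),\ldots,\Lambda(yh_m)$ are linearly independent over $\Ff_p(t)$.
\begin{enumerate}
\item We have $\per_\gamma(\Omega)=\Ff$.
\item If $\gamma$ acts on $\Ff$ as $\fr^{-1}$, then $\Lambda$ maps $BW\cap(\gamma-1)\Omega$ into the $\Ff_p(t)$-span of $\Lambda(yh_1),\ldots,\Lambda(yh_m)$.
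\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma \ref{basic}(1), Item (1) depends only on the restriction of $\gamma$ to the perfect field generated by $y$, the $w_{e,i}$, and the $z_j$. The same is true of the assumption. This field is regular over $\Ff_p$, so we may assume throughout that $\gamma$ acts on $\Ff$ as $\fr^{-1}$.

Let $\Gamma$ be the multiplicative group generated by all $w_{e,i}$. The ring $S:=B[\Gamma]\subseteq\Omega$ is the perfection of a Laurent polynomial ring over $B$. Let $k$ be its fraction field and $\Omega_0:=k^{\alg}$. On the $e$-th factor of $\Gamma$, the map $\gamma^{\mu_e+\nu_e}$ raises elements to the power $p^{\nu_e}$. So $1$ is the only periodic element of $\Gamma$.

We claim that if $h\in k$ and $(\gamma^j-1)h\in S$ for some $j>0$, then $h\in S$. Write $h=f_1/f$ in lowest terms in a Laurent polynomial ring whose perfection is $S$. Taking $p$-th powers and using unique factorization, we see that
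$$\{f_2\in S\mid f_2h\in S\}=fS .$$
This ideal is invariant under $\gamma^j$, so $\gamma^j(f)/f\in S^\times=B^\times\Gamma$. Therefore $\gamma^j$ permutes the finite set of ratios of the monomials occurring in $f$. Hence only one monomial occurs, which proves the claim.

It follows that $\per(k)=\per(B)\subseteq\Ff$, so $\Omega_0$ is normalized. The projection $S\to BW$ along the remaining monomials commutes with $\gamma$, so the claim also gives
$$BW\cap(\gamma-1)k=(\gamma-1)BW\subseteq\ker\Lambda .$$
Since $V$ is torsion-free, Lemma \ref{basic}(2) improves this to
$$BW\cap(\gamma-1)\Omega_0\subseteq\ker\Lambda .$$
Clearing denominators, we see that every $\Ff_p(t)$-linear relation in $N(\Omega_0)$ between classes of elements of $BW$ also holds between their images under $\Lambda$. In particular, $[yh_1],\ldots,[yh_m]$ are linearly independent. We now adjoin $z_1,\ldots,z_m$ one at a time. By Lemma \ref{sum}, the field $\Omega$ is normalized and the kernel of $N(\Omega_0)\to N(\Omega)$ is spanned by these classes. Both items follow.
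\end{proof}

We return to the notation of $S_n$. Let the coordinates of $\xx$ be algebraically independent over $\Ff_p$, and let $K:=\Ff_p(\xx)^{\perf}$. The coordinates of $\Phi(\xx)$ also generate $K$ as a perfect field, so there is $\sigma\in\aut(K)$ with $\sigma(\xx)=\Phi(\xx)$. We extend $\sigma$ to $K^{\alg}$ in such a way that it acts on $\Ff$ as $\fr^{-1}$.

\begin{prop}\label{complete}
If $n\geqslant1$ does not halt, then there is $\tau\in\gal(K)$ commuting with $\sigma$ such that $\chi_\tau(xy\,w_{*,n})=1$. In particular, $S_n$ has a solution in $(K^{\alg},\sigma,\tau)$.
\end{prop}
\begin{proof}
We write $w,z,z'$ for the corresponding subtuples of $\xx$.

\smallskip\noindent
\emph{Step 1: periodic elements.} Let $\Omega_1:=\Ff_p(y,w,z)^{\alg}$. Lemma \ref{linear} applies to $(\Omega_1,\sigma)$ with $(\mu_e,\nu_e)=(a_e,1)$. Indeed, the $*$-coordinates of the vectors $\Lambda(yh_r)$ are $1,s,\ldots,s^{M-1}$, which are linearly independent over $\Ff_p(s^M)$. So $\Omega_1$ is normalized for $\sigma$.

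The lemma also applies to $(\Ff_p(x,w,z')^{\alg},\alpha)$, with $x$ in place of $y$ and $(\mu_e,\nu_e)=(1,a_e)$. Here the relevant vectors are $\epsilon_*-\epsilon_r$ $(r\in I)$, which are linearly independent. So the $\alpha$-periodic elements of this field lie in $\Ff$. We adjoin to it first $y$, which is fixed by $\alpha$, and then the elements $z_r$, which satisfy $\alpha(z_r)=z_r^p-\alpha(yh_r)$. Lemma \ref{basic}(3) gives
\begin{equation}\label{per}
\per_\alpha(K^{\alg})=\Ff_p(y)^{\alg}.
\end{equation}
From now on, $B$, $\lambda$, and $\Lambda$ refer to $(\Omega_1,\sigma)$. By \eqref{per}, we have $\fix_\alpha(K^{\alg})=B$.

\smallskip\noindent
\emph{Step 2: the character.} We show that
$$y\,w_{*,n}\notin(\sigma-1)\Omega_1+\sum_{r\in I}Bh'_r .$$
Otherwise, by Lemma \ref{linear}(2), there are $v_r\in B$ and $R_r\in\Ff_p(t)$ such that
$$s^n\epsilon_*-\sum_{r\in I}\lambda(v_r)(s^{-1})(\epsilon_*-\epsilon_r)=\sum_{0\leqslant r<M}R_r\cdot\Lambda(yh_r).$$
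Adding up the coordinates on each side, we get the identity from Lemma \ref{flow}. Then $n$ halts, a contradiction.

So there is an additive map $\psi:N(\Omega_1)\to\Ff_p$ which sends $[y\,w_{*,n}]$ to $1$ and vanishes on the image of each $Bh'_r$. By Proposition \ref{create}, there is an automorphism $\tau$ of $\Omega_1(x)^{\alg}$ over $\Omega_1(x)$ which commutes with $\sigma$ and satisfies
\begin{equation}\label{values}
\chi_\tau(xy\,w_{*,n})=1,\qquad\chi_\tau(v\,xh'_r)=0\quad(v\in B,\ r\in I).
\end{equation}

\smallskip\noindent
\emph{Step 3: the remaining unknowns.} Commuting with $\sigma$ is the same as commuting with $\alpha$. We adjoin the elements $z'_r$ one at a time, using Proposition \ref{torsor} with $\gamma=\alpha$ and $b=xh'_r$. At each stage, its assumptions hold by \eqref{per}, by \eqref{values}, and because $\tau$ is trivial on $\Omega_1(x)$. We end with an automorphism of $K^{\alg}$ which fixes $\xx$ and has the required properties.
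\end{proof}

\begin{theorem}\label{main}
Let $p$ be a prime number. There is no algorithm deciding whether a $\Zz^2$-system has a solution in some algebraically closed field of characteristic $p$ with two commuting automorphisms. The same holds if the characteristic is not specified.
\end{theorem}
\begin{proof}
The system $S_n$ is computable from $n$. By Lemma \ref{sound} and Proposition \ref{complete}, it has such a solution if and only if $n$ does not halt. So Fact \ref{conway} applies. For the last statement, we add the equation $p=0$.
\end{proof}

\begin{cor}
The universal theory of models of $\mathrm{ACFA}$ with an automorphism is undecidable.
\end{cor}
\begin{proof}
Let $(\Omega,\sigma,\tau)$ be an algebraically closed $\Zz^2$-field, and embed $(\Omega,\sigma)$ into a model of ACFA. Isomorphisms between algebraically closed difference subfields of such a model are elementary \cite[Section 1]{CH}, so $\tau$ extends to an automorphism of an elementary extension. Hence the two classes have the same universal theory.
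\end{proof}

We can also phrase the result in terms of Galois theory. Let $K_n:=K(u_i\mid i\in\Zz)$, where $\wp(u_i)=\sigma^i(xy\,w_{*,n})$. A non-trivial $\Ff_p$-linear combination of the right-hand sides has a simple pole at $x=\infty$, so it does not belong to $\wp K$. Thus $K_n$ is a $\Zz^2$-field, where $\sigma(u_i):=u_{i+1}$, $\tau(u_i):=u_i+1$, and $\tau$ is trivial on $K$. Lemma \ref{sound} and Proposition \ref{complete} give the following.

\begin{cor}\label{extend}
The action of $\Zz^2$ on $K_n$ extends to $K_n^{\alg}$ if and only if $n$ does not halt. In particular, the set of such $n$ is undecidable.
\end{cor}

\section{Characteristic zero, other groups, and summary}\label{sec4}

\subsection{The field of complex numbers}
With one more automorphism, we can force a valuation of residue characteristic $2$ and apply Section \ref{sec3} to the residue field. We need the following results.

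\begin{fact}\label{val}
\begin{enumerate}
\item {\rm(Koenigsmann, see \cite[Theorem 5.4.3]{EP})} If a Sylow $3$-subgroup of $\gal(F)$ is abelian and not procyclic, then $F$ has a henselian valuation whose residue characteristic is not $3$ and whose value group is not $3$-divisible.
\item {\rm(\cite[Theorem 4.4.2]{EP})} Two henselian valuation rings of a field are comparable if their residue fields are not separably closed.
\item {\rm(\cite[Corollary 4]{Poo})} Let $k$ be algebraically closed of characteristic $p$, and let $\mathrm W(k)$ be its ring of Witt vectors. The Hahn series field $k((T^{\Qq}))$ is algebraically closed. The quotient of the Hahn series ring $\mathrm W(k)((X^{\Qq}))$ by the ideal
$$\Big\{\sum a_qX^q\ \Big|\ \sum_{j\in\Zz}a_{q+j}p^j=0\text{ for all }q\in\Qq\Big\}$$
is an algebraically closed field containing $\mathrm W(k)$.
\end{enumerate}
\end{fact}

\begin{theorem}\label{zero}
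There is no algorithm deciding, for a given $\Zz^3$-system, whether it has a solution in $\Cc$ for some three commuting automorphisms of $\Cc$.
\end{theorem}
\begin{proof}
By the L\"owenheim--Skolem theorem, we may allow all algebraically closed fields of characteristic $0$. We take $p=2$ and call the automorphisms $\theta,\tau,\rho$. Let $S'_n$ be the following system in the unknowns $\xx,u,\zeta,\pi,c,b,b'$, and $\eta_d$. Here $d$ runs over $b$, $b'$, and the terms $2a^3$, where $a$ is a coordinate of $\xx$.
\begin{enumerate}
\item[(a)] $\theta(\xx)=\Phi(\xx)^2$ (squared coordinatewise), $\ u^2-u=xy\,w_{*,n}$, $\ \tau(u)=1-u$.
\item[(b)] $\zeta^2+\zeta+1=0$, $\ \pi^3=2$, $\ c^3=b$, $\ bb'=2$, $\ \eta_d^3=1+d$.
\item[(c)] $\tau(c)=\zeta c$, $\ \rho(c)=c$, $\ \tau(\pi)=\pi$, $\ \rho(\pi)=\zeta\pi$.
\item[(d)] $\xx$, $\zeta$, and all $\eta_d$ are fixed by $\tau$ and $\rho$.
\end{enumerate}
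We show that $S'_n$ is solvable if and only if $n$ does not halt.

\smallskip
Suppose that $S'_n$ has a solution, and let $F$ be the common fixed field of $\tau$ and $\rho$. We have $\theta(F)=F$. The group $\gal(F)$ is topologically generated by $\tau$ and $\rho$, so it is abelian. By (c) and Kummer theory, it maps onto $C_3\times C_3$, and the classes of $2$ and $b$ form a basis of $F^\times/(F^\times)^3$. Let $v$ be a valuation given by Fact \ref{val}(1).

If $d\in F$ is not a cube and $1+d$ is a cube, then $v(d)\geqslant0$. Indeed, otherwise $1+1/d$ would be a non-zero cube by Hensel's lemma, and so $d$ would be a cube. Hence $v(b),v(b')\geqslant0$. These values are not both zero, since the value group is not $3$-divisible. So $v(2)>0$. Applying powers of $\theta$ to the equations $\eta_d^3=1+d$, we also get
\begin{equation}\label{bound}
v\big(2\,\theta^j(a)^3\big)\geqslant0\qquad\text{for all $j\geqslant0$ and all coordinates $a$ of $\xx$.}
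\end{equation}
We replace $v$ by its coarsening whose maximal ideal is the radical of $(2)$. It is henselian and it still satisfies \eqref{bound}. Moreover, if now $v(a)<0$, then $v(2a^m)<0$ for all large $m$.

Let $\mathcal O$ be the valuation ring. We check that the coordinates of $\xx$ lie in $\mathcal O$. If $a$ is one of $x,y,w_{e,i}$, then $\theta^j(a)=a^{2^l}$ for some $j,l>0$, so \eqref{bound} gives $a\in\mathcal O$. All the forward $\theta$-iterates of these coordinates are monomials in them, so they lie in $\mathcal O$ too. If $a$ is $z_r$ or $z'_r$ and $v(a)<0$, then (a) gives $v(\theta^j(a))\leqslant2^jv(a)$ by induction, contradicting \eqref{bound}.

So the polynomial $U^2-U-xy\,w_{*,n}$ has coefficients in $\mathcal O$ and a separable reduction. Its roots $u$ and $1-u$ are distinct and are exchanged by $\tau$, so they are not in $F$. By Hensel's lemma, the residue field of $\mathcal O$ is not separably closed. By Fact \ref{val}(2), the rings $\mathcal O$ and $\theta(\mathcal O)$ are comparable. In both of them the maximal ideal is the radical of $(2)$, so they are equal.

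Hence the unique extension of $\mathcal O$ to $F^{\alg}$ is preserved by $\theta$ and $\tau$. Its residue field is algebraically closed of characteristic $2$, with induced commuting automorphisms $\bar\theta,\bar\tau$. The residues of $\xx$ and $u$ solve $S_n$ for the pair $(\fr^{-1}\circ\bar\theta,\bar\tau)$. By Lemma \ref{sound}, $n$ does not halt.

\smallskip
Conversely, suppose that $n$ does not halt. Let $(k,\sigma,\tau)$ and the solution $\bar\xx,\bar u$ of $S_n$ be given by Proposition \ref{complete}. Both $\theta:=\fr\circ\sigma$ and $\tau$ are trivial on $\Ff$. Choose a homomorphism $\omega:\Qq/\Zz\to\Ff^\times$ with $\omega(1/3)\neq1$. As in \cite{BH,BK26}, we extend $\theta$ and $\tau$ to commuting automorphisms of $k':=k((T^{\Qq}))$ by
$$\theta\Big(\sum a_qT^q\Big):=\sum\theta(a_q)T^q,\qquad\tau\Big(\sum a_qT^q\Big):=\sum\omega(q)\tau(a_q)T^q .$$
They act on $\mathrm W(k')$ by functoriality and on $\mathrm W(k')((X^{\Qq}))$ coefficientwise. Writing $\langle\cdot\rangle$ for Teichm\"uller lifts, we put
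$$\rho\Big(\sum a_qX^q\Big):=\sum\langle\omega(q)\rangle\,a_qX^q .$$
These three automorphisms commute and preserve the ideal from Fact \ref{val}(3). So they act on the quotient, which is an algebraically closed field of characteristic $0$ in which $X=2$.

The map $\mathbf a\mapsto\theta^{-1}(\Phi(\mathbf a)^2)$ preserves the set of lifts of $\bar\xx$ to $\mathrm W(k')$. It is a contraction of this set, because $a\equiv a'\bmod 2^j$ implies $a^2\equiv (a')^2\bmod 2^{j+1}$ for $j\geqslant1$. Let $\xx$ be its unique fixed point. By uniqueness, $\tau(\xx)=\xx$. We put
$$\zeta:=\langle\omega(1/3)\rangle,\quad\pi:=X^{1/3},\quad c:=\langle T^{1/3}\rangle,\quad b:=\langle T\rangle,\quad b':=2\langle T^{-1}\rangle .$$
Each $1+d$ has residue $1$ or $1+T$, which has a cube root in $\Ff_2[[T]]$. Let $\eta_d$ be the Hensel lift of this root, and let $u$ be the Hensel lift of $\bar u$. The uniqueness of Hensel lifts gives $\tau(\eta_d)=\eta_d$ and $\tau(u)=1-u$. Since $\rho$ is trivial on $\mathrm W(k')$, we have a solution of $S'_n$.
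\end{proof}

\subsection{Groups with free subgroups}
We now consider arbitrary $G$-fields. We use the following construction twice. Let $k$ be a $G$-field, and let $A\supseteq k^\times$ be a $G$-module such that $A/k^\times$ is free abelian. Then $A$ is the group of units of a Laurent polynomial ring over $k$, and the actions on $k$ and $A$ combine to an action on this ring. So $A$ is a submodule of $L^\times$ for some $G$-field extension $L$ of $k$.

The next lemma is related to the theme of \cite{BK}, that existentially closed $G$-fields tend not to be algebraically closed. We use homology of $G$ in place of its profinite completion.

\begin{lemma}\label{nonpower}
Let $G$ be a finitely presented group which is not free and contains a non-abelian free group, and let $r\geqslant1$. There are a prime $\ell$, an existentially closed $G$-field $K\supseteq\Cc$, a free subgroup $F\leqslant G$ of rank $r$, and $b\in K$ which is fixed by $F$ and is not an $\ell$-th power in $K$.
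\end{lemma}
\begin{proof}
We first find a prime $\ell$ and an $\Ff_\ell[G]$-module $N$ with $H_2(G,N)\neq0$. If $G$ contains $C_\ell$ for some prime $\ell$, we take $N:=\Ff_\ell[G/C_\ell]$ and use Shapiro's lemma. Suppose that $G$ is torsion-free and there is no such $N$ for $\ell=2$. Then the augmentation ideal of $\Ff_2[G]$ is flat and finitely presented, hence projective. But a torsion-free group of cohomological dimension at most one over a non-zero ring is free, by the Stallings--Swan theorem \cite{Swan}. This is a contradiction.

Let $N_1$ be the kernel of an epimorphism from a free $\Zz[G]$-module onto $N$. It is a free abelian group. Let $G$ act trivially on $\Cc$. Since $\Cc^\times$ is divisible, we have
$$\Ext^1_{\Zz[G]}(N_1,\Cc^\times)\cong\Ext^2_{\Zz[G]}(N,\Cc^\times)\cong\Hom\big(H_2(G,N),\Cc^\times\big).$$
This group is non-zero and it is killed by $\ell$. Let $A$ be a non-split extension of $N_1$ by $\Cc^\times$. By the construction above, $A\subseteq K^\times$ for some existentially closed $G$-field $K\supseteq\Cc$. If all elements of $A$ were $\ell$-th powers in $K$, then $A':=\{a\in K^\times\mid a^\ell\in A\}$ would be another extension of $N_1$ by $\Cc^\times$. The class of $A$ would be $\ell$ times the class of $A'$, hence zero. So some $c\in K^\times$ is not an $\ell$-th power.

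Choose free subgroups $F,F'\leqslant G$ of rank $r$ which generate their free product. Consider the map
$$\Zz[G]\to\Zz[G/F]\oplus\Zz[G/F'],\qquad g\mapsto(gF,gF').$$
Up to a sign on the second summand, it is the boundary map of a disjoint union of Bass--Serre trees. So it is injective, with a free abelian cokernel. We push it out along the map $\Zz[G]\to K^\times$ sending $1$ to $c$, and we apply the construction again. In the resulting extension of $K$, we have $c=bb'$, where $F$ fixes $b$ and $F'$ fixes $b'$. By existential closedness, there are such $b,b'$ in $K$. One of them is not an $\ell$-th power.
\end{proof}

\begin{theorem}\label{groups}
Let $G$ be a finitely presented group containing a non-abelian free group. Then solvability of $G$-systems in $G$-fields is decidable if and only if $G$ is free. The same holds for $G$-fields of characteristic $0$.
\end{theorem}
\begin{proof}
The case of a free group with basis $s_1,\ldots,s_r$ is standard, and we recall the argument. Unsolvable systems are recursively enumerable by the completeness theorem. After adding unknowns, a system has the form $P(\xx,s_1(\xx),\ldots,s_r(\xx))=0$. It is solvable if and only if $P$ has a zero $(\mathbf a_0,\ldots,\mathbf a_r)$ in a finitely generated field such that all $\mathbf a_i$ have the same ideal over the prime field. Indeed, the isomorphisms $\mathbf a_0\mapsto\mathbf a_i$ extend to automorphisms of a large algebraically closed field. So solvable systems are recursively enumerable too.

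Suppose that $G$ is not free. By Mihailova's theorem \cite{Mih}, there is a subgroup $H=\langle h_1,\ldots,h_r\rangle$ of $F_2\times F_2$ with undecidable membership problem. We regard $F_2\times F_2$ as a subgroup of $\mathrm{GL}_4(\Zz)$. Its center is trivial, so distinct elements of it are not proportional.

Take $\ell,K,F,b$ from Lemma \ref{nonpower}. Let $s_1,\ldots,s_r$ be a basis of $F$, and let $\phi:F\to H$ send $s_i$ to $h_i$. The element $b$ is not an $\ell$-th power in any $G$-field extending $K$. By compactness, there is a $G$-system $\Sigma(v,\mathbf v)$ which is solvable in $K$ with $v=b$, and which implies in every $G$-field that $v$ is not an $\ell$-th power. For $m\in F_2\times F_2$, we consider the following system, where $X$ is a $4\times4$ matrix of unknowns:
$$\Sigma(v,\mathbf v),\qquad s_i(X)=Xh_i\ \ (1\leqslant i\leqslant r),\qquad\tr(X)=y^\ell,\qquad\tr(Xm)=vz^\ell,\qquad zz'=1 .$$
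If $m=\phi(g)$ for some $g\in F$, then a solution satisfies $g(y)^\ell=\tr(Xm)=vz^\ell$, contradicting $\Sigma$. It remains to find a solution in characteristic $0$ when $m\notin H$.

Let $F$ act on $\mathrm{Mat}_4(\Zz)$ by left multiplication through $\phi$. Put $V:=\Zz[G]\otimes_{\Zz[F]}\mathrm{Mat}_4(\Zz)$, and let $L$ be the fraction field of the polynomial ring $K\otimes_{\Zz}\mathrm{Sym}(V)$, with the diagonal action of $G$. Let $X$ be the matrix over $L$ such that $\tr(Xa)=1\otimes a\in V$ for all $a\in\mathrm{Mat}_4(\Zz)$. Then $s_i(X)=Xh_i$. Consider the $G$-invariant set of linear forms
$$D:=\{g\otimes1\mid g\in G\}\cup\{g(b)^{-1}(g\otimes m)\mid g\in G\}.$$
Suppose that $g\otimes a$ and $g'\otimes a'$ are proportional, where $a,a'\in\{1,m\}$. Then $g'=gf$ for some $f\in F$, and $a=\phi(f)a'$. Since $m\notin H$, we get $a=a'$ and $\phi(f)=1$. We also have $g'(b)=g(b)$. So distinct members of $D$ are not proportional, and they are independent in $L^\times/(L^\times)^\ell$.

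By Kummer theory, the ring $L[Y_d\mid d\in D]/(Y_d^\ell-d)$ is a field. The group $G$ acts on it by $g(Y_d):=Y_{g(d)}$ (compare \cite[Section 1.11]{Survey} and \cite{Yan}). We get a solution with $v:=b$, $y:=Y_{1\otimes1}$, and $z:=Y_{b^{-1}(1\otimes m)}$.
\end{proof}

\subsection{Summary}\label{summary}
Consider the universal theory of algebraically closed fields with $d\geqslant1$ commuting automorphisms. In positive or unspecified characteristic, it is decidable if and only if $d=1$. In characteristic $0$, it is decidable for $d=1$ and undecidable for $d\geqslant3$. This leaves one case.

\begin{question}
Is solvability of $\Zz^2$-systems in algebraically closed $\Zz^2$-fields of characteristic $0$ decidable?
\end{question}

For arbitrary $G$-fields, Theorem \ref{groups} covers all finitely presented groups with a non-abelian free subgroup. The systems $S_n$ say nothing about arbitrary $\Zz^2$-fields, since each $S_n$ has a solution in the field $K_n$ from Corollary \ref{extend}.

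\begin{question}
Is the universal theory of all $G$-fields decidable for $G=\Zz^2$, or for $G=\Zz\times C_2$?
\end{question}

\end{document}
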